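\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\ii{\mathrm i}
\def\ch{\mathrm{ch}}
\def\div{\operatorname{div}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title{Non-polyhedral Gromov norms in negatively curved $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the unit ball of the Gromov norm on the second homology of a closed complex hyperbolic surface is a polyhedron only when the second Betti number is one. We also find a hyperbolic group whose Gromov norm has a transcendental directional derivative at an integral class. Thus Thurston's description of the norm in dimension three does not extend to hyperbolic groups.
\end{abstract}

\maketitle

\section{Introduction}

If $N$ is a closed oriented hyperbolic $3$-manifold, the Gromov norm
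$$\|\zeta\|=\inf\Big\{\sum_j|r_j|:\ \sum_j r_j\Delta_j\text{ is a singular cycle representing }\zeta\Big\}$$
on $H_2(N;\R)$ has a simple shape: its unit ball is a polyhedron with finitely many vertices, all of them rational.

Two theorems go into this statement. Thurston \cite{thurston} proved it for the norm defined by embedded surfaces, and Gabai \cite{gabai} proved that the Gromov norm is twice that norm.

The Gromov norm is defined on the second homology of every group. On a rational class $\zeta$ it is the infimum of $-2\chi(\Sigma)/d$ over all maps of closed oriented surfaces $\Sigma$, without spherical components, that represent a positive multiple $d\zeta$. Rationality questions for this norm and for its relative version, stable commutator length, go back to Gromov \cite[6.C]{gromov93}; see \cite{scl} for an account. Calegari showed that stable commutator length is piecewise rational linear in free groups \cite{calegari-free}, and deduced that the unit ball is a finite rational polyhedron for hyperbolic graphs of free groups with cyclic edge groups \cite{calegari-homology}. Chen \cite{chen} proved piecewise rational linearity for a large class of graphs of groups. Zhuang \cite{zhuang} found transcendental values in finitely presented groups, but his groups contain free abelian subgroups of infinite rank. Whether the unit ball is a finite rational polyhedron for every hyperbolic group, or even for every closed negatively curved manifold, has to our knowledge remained open.

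We show here that the answer is no.

Some notation is needed for the statement. From now on $M$ is a closed complex hyperbolic manifold of complex dimension $n\geq 2$, with holomorphic sectional curvature $-1$ and K\"ahler form $\omega$, and we set $\kappa=[\omega]/\pi\in H^2(M;\R)$. A \emph{special submanifold} is a closed, connected, immersed, totally geodesic complex submanifold $Y$ of dimension $k$, with $1\leq k\leq n$. In particular $M$ is special. Each such $Y$ defines a class $\zeta_Y\in H_2(M;\R)$ by
\begin{equation}\label{zeta.def}
\langle[\sigma],\zeta_Y\rangle=\pi\,\frac{\int_Y\sigma\wedge\omega^{k-1}}{\int_Y\omega^k}\quad\text{for every closed $2$-form }\sigma.
\end{equation}
The classes $\kappa$ and $\zeta_Y$ are rational, because $c_1(M)=-(n+1)\kappa/4$.

\begin{thm}\label{main.thm}
The Gromov norm on $H_2(M;\R)$ has the following properties.
\begin{itemize}
\item[(a)] It equals $1$ at $\zeta_M$ and is differentiable there, with differential $\kappa$.
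\item[(b)] The face $\{\zeta:\|\zeta\|=\langle\kappa,\zeta\rangle=1\}$ of its unit ball is the closed convex hull of the classes $\zeta_Y$.
\item[(c)] If $M$ carries a nonzero holomorphic $2$-form, the unit ball is not a polyhedron.
\end{itemize}
When $n=2$, the unit ball is a polyhedron if and only if $b_2(M)=1$.
\end{thm}

The complex hyperbolic surfaces with $b_2=1$ are the fake projective planes \cite{prasad-yeung}, and no nontrivial finite cover of a complex hyperbolic surface is one of them. So every closed complex hyperbolic surface has a finite cover with non-polyhedral norm. The proof of (c) also shows that the norms of integral classes cannot all be rational with a common denominator.

Rationality of the tangent planes fails as well.

\begin{thm}\label{slope.thm}
There are a hyperbolic group $\Lambda$ and classes $\zeta,\zeta'\in H_2(\Lambda;\Z)$ for which
$$\lim_{t\to+\infty}\big(\|\zeta'+t\zeta\|-t\|\zeta\|\big)$$
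is a transcendental number.
\end{thm}

We do not decide whether an integral class in a hyperbolic group can itself have irrational norm, nor the corresponding questions for stable commutator length.

The method comes from the work of Calegari, Marques, and Neves \cite{cmn} on areas of minimal surfaces in $3$-manifolds. They show that asymptotic equality in the Gauss--Bonnet bound for the area produces totally geodesic discs, whose boundary circles form a set invariant under the fundamental group. By the theorems of Ratner and Shah, such a set either contains all circles or comes from closed totally geodesic surfaces, and a non-concentration argument excludes the second option.

We run this argument twice. Toledo's inequality $\langle\kappa,\zeta\rangle\leq\|\zeta\|$ replaces the Gauss--Bonnet bound, and boundaries of complex geodesics, called chains, replace round circles. Applied to nearly extremal cycles, the argument gives (b). Applied to bounded cocycles it gives (a), in a stronger form: exactly one bounded cohomology class of norm one takes the value $1$ on $\zeta_M$ (Theorem \ref{cocycle.thm}).

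The second application is the main point of the paper. The difficulty is that a measurable cocycle provides no surfaces from which to extract discs. We show instead that an extremal cocycle attains its maximum along every chain, so that its second derivative across the chains is a positive invariant measure. Ratner's theorem classifies this measure. Non-concentration holds because the measure is also the coefficient of a closed $2$-form, and such a form cannot charge a submanifold of codimension four. Together, (a) and (b) exhibit a smooth point of the unit sphere whose face has positive codimension in the tangent plane, which is impossible for a polyhedron.

Several earlier results are close to ours.

The inequality $\langle\kappa,\zeta\rangle\leq\|\zeta\|$ is due to Domic and Toledo \cite{domic-toledo}, and Toledo \cite{toledo} showed that a closed surface attaining it is homotopic into a complex geodesic. Part (b) is an asymptotic form of that theorem. Jungreis \cite{jungreis} applied Ratner's theorem to limits of efficient fundamental cycles of real hyperbolic manifolds. M\"oller and Toledo \cite{moller-toledo} and Koziarz and Maubon \cite{koziarz-maubon} applied it to complex geodesics.

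Burger and Iozzi \cite{bi-forms,bi-cartan} discovered the averaging formula \eqref{transfer} below and used it to show that boundary maps of maximal representations respect chains. Their work, and that of Pozzetti \cite{pozzetti} and Koziarz--Maubon \cite{koziarz-maubon}, concerns extremal classes induced by representations into Hermitian Lie groups. To bound the Gromov norm from above one has to treat all bounded classes, and Theorem \ref{cocycle.thm} involves no representation.

The nearest analogue of (a) is Calegari's theorem \cite{calegari-faces} that the rotation quasimorphism is essentially the only extremal quasimorphism for the boundary of a compact hyperbolic surface. In that setting the face has codimension one. Finally, the passage from a function of two points to a $2$-form on a space of curves, by a mixed second derivative, is familiar from the study of cross ratios \cite{otal} and of Hilbert's fourth problem \cite{alvarez-paiva}.

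\section{Notation and preliminaries}

We fix conventions and collect the known results that will be used.

Give $\C^{n+1}$ the Hermitian form $\langle(p,s),(q,t)\rangle=p\cdot\bar q-s\bar t$. The negative lines form the unit ball $B\subset\C^n$, with origin $o$, and the null lines form its boundary sphere $S$. The sectional curvature of $B$ lies in $[-1,-1/4]$. We write $G=\mathrm{PU}(n,1)$ and $M=\Gamma\backslash B$, and normalize Haar measure so that $\Gamma\backslash G$ has volume one. The spaces of ordered pairs and triples of distinct points of $S$ are $S^{(2)}$ and $S^{(3)}$.

\subsection{Chains and the Cartan invariant}

A subspace $U\subset\C^{n+1}$ of signature $(k,1)$ defines a totally geodesic ball $B_U\subset B$. When $k=1$ it is a \emph{complex geodesic}, and its oriented boundary is a \emph{chain}. Let $\mathcal C$ be the manifold of chains. The group $G$ is transitive on $\mathcal C$ and on $S^{(2)}$. Two distinct points lie on exactly one chain, which gives an equivariant submersion
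$$\ch:S^{(2)}\to\mathcal C$$
with connected fibers. A \emph{positive triple} consists of three distinct points of a chain in positive cyclic order.

Let $\mathcal T$ be the set of triples in $\overline B{}^3$ in which no point of $S$ is repeated. The \emph{Cartan invariant} is
$$c(p,q,r)=\frac2\pi\big(\arg(1-p\cdot\bar q)+\arg(1-q\cdot\bar r)+\arg(1-r\cdot\bar p)\big),$$
with arguments in $(-\pi/2,\pi/2)$. It is continuous, alternating, and $G$-invariant on $\mathcal T$. On $B^3$ it equals $\frac1\pi\int_\Delta\omega$, where $\Delta$ is the geodesic triangle with the given vertices. Moreover $|c|\leq1$, and $c=1$ exactly on positive triples \cite{toledo}, \cite[Chapter 7]{goldman}.

Fix a plane $V$ of signature $(1,1)$ with $o\in B_V$. Let $C_0$ be its chain and $W=V^\perp$. Choose a basis $e_1,e_2$ of $V$ made of null vectors, with $\langle e_1,e_2\rangle\in\ii\R$, so that $([e_1],[e_1+e_2],[e_2])$ is a positive triple. If $V_\R$ is the real span of $e_1,e_2$, the points of $C_0$ are the lines $[e]$ with $e\in V_\R\setminus\{0\}$.

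Let $H<G$ be the group $\mathrm{SU}(V)$, acting trivially on $W$. It acts on $V_\R$ as $\mathrm{SL}(V_\R)$. For $e\in V_\R$ and $w\in W$ define $e\otimes w\in\mathfrak g=\mathfrak{su}(n,1)$ by
$$(e\otimes w)(v)=\langle v,e\rangle w-\langle v,w\rangle e.$$
Note that $e\otimes w$ annihilates $e$. We have
\begin{equation}\label{splitting}
\mathfrak g=\mathfrak h\oplus\mathfrak c\oplus\mathfrak m,\qquad \mathfrak m=V_\R\otimes_\R W,
\end{equation}
where $\mathfrak c$ is the centralizer of $\mathfrak h$. The stabilizer of $C_0$ has Lie algebra $\mathfrak h\oplus\mathfrak c$, and so $T_{C_0}\mathcal C=\mathfrak m$.

\subsection{Bounded cocycles}

Let $\Lambda$ be a group. By the Hahn--Banach theorem, the linear functionals on $H_2(\Lambda;\R)$ that are bounded above by the Gromov norm are exactly those induced by classes $\alpha\in H^2_b(\Lambda;\R)$ with $\|\alpha\|\leq1$ \cite{gromov82}. The formula for the directional derivative of a convex function then reads
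\begin{equation}\label{derivative}
\lim_{t\to+\infty}\big(\|\zeta'+t\zeta\|-t\|\zeta\|\big)=\max\{\langle\alpha,\zeta'\rangle:\|\alpha\|\leq1,\ \langle\alpha,\zeta\rangle=\|\zeta\|\}.
\end{equation}

Let $\mathcal Z$ be the space of alternating $\Gamma$-invariant functions $\beta\in L^\infty(S^3)$ such that, almost everywhere,
$$\beta(x,y,z)=\beta(x',x,y)+\beta(x',y,z)+\beta(x',z,x).$$
The next theorem holds for $n=1$ too.

\begin{thm}\label{boundary.thm}\
\begin{itemize}
\item[(i)] The space $\mathcal Z$ is isometrically isomorphic to $H^2_b(\Gamma;\R)$. The element $c\in\mathcal Z$ corresponds to the class of the cocycle $(u,v)\mapsto c(o,uo,uvo)$, whose image in $H^2(M;\R)$ is $\kappa$.
\item[(ii)] For every $\beta\in\mathcal Z$ and almost every $\tau\in S^3$,
\begin{equation}\label{transfer}
\int_{\Gamma\backslash G}\beta(g\tau)\,dg=\langle\beta,\zeta_M\rangle\,c(\tau).
\end{equation}
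\end{itemize}
\end{thm}

The isomorphism in (i) is due to Burger and Monod \cite{burger-monod}. For (ii) see \cite{bi-forms,bi-cartan}. The left side of \eqref{transfer} is the transfer of $\beta$ to the continuous bounded cohomology of $G$, which in degree two is the line spanned by $c$. The coefficient can be read in de Rham cohomology, where the transfer sends a closed form $\sigma$ to $\int_{\Gamma\backslash G}g^*\sigma\,dg=\langle[\sigma],\zeta_M\rangle\,\omega/\pi$.

\begin{lemm}\label{norm.one}
For every special submanifold $Y$ we have $\|\zeta_Y\|=\langle\kappa,\zeta_Y\rangle=1$.
\end{lemm}
\begin{proof}
By \eqref{transfer}, $|\langle\beta,\zeta_M\rangle|\leq\|\beta\|_\infty$ for all $\beta\in\mathcal Z$, and so $\|\zeta_M\|\leq1$. The same argument applies to the complex hyperbolic manifold $Y$. The map $Y\to M$ does not increase norms, so $\|\zeta_Y\|\leq1$. On the other hand $\|\zeta_Y\|\geq\langle\kappa,\zeta_Y\rangle=1$, because $|c|\leq1$.
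\end{proof}

\subsection{Invariant measures}

Call a subspace $U$ of signature $(k,1)$, $k\geq1$, \emph{special} if its stabilizer in $\Gamma$ acts cocompactly on $B_U$. The quotient is then a special submanifold $Y_U$. The stabilizer is finitely generated and has limit set $\partial B_U$, so there are only countably many special subspaces. Set
$$G_U=\{g\in G:gV\subset U\}.$$
This is a submanifold of $G$ of codimension $4(n-k)$.

Let $P$ be the bundle of complex lines tangent to $M$. We identify it with $\Gamma\backslash G/K$, where $K$ is the compact stabilizer of the line $\ell_0=T_oB_V$. A $2$-form $\sigma$ on $M$ defines a function on $P$, and hence on $\Gamma\backslash G$, by $\hat\sigma(\C v)=\sigma(v,\ii v)$ for unit vectors $v$.

The following is a standard consequence of Ratner's measure classification; compare \cite{koziarz-maubon,moller-toledo}. We include the deduction.

\begin{prop}\label{ratner.prop}
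For each ergodic $H$-invariant probability measure $\mu$ on $\Gamma\backslash G$ there is a special subspace $U$ such that
\begin{itemize}
\item[(i)] $\mu$ is carried by the image of $G_U$, and is Haar measure if $U=\C^{n+1}$;
\item[(ii)] $\pi\int\hat\sigma\,d\mu=\langle[\sigma],\zeta_{Y_U}\rangle$ for every closed $2$-form $\sigma$ on $M$.
\end{itemize}
\end{prop}
\begin{proof}
The group $H$ is generated by unipotent one-parameter subgroups. By Ratner's theorem \cite{ratner}, $\mu$ is the $L$-invariant probability measure on a closed orbit $\Gamma gL$, for some closed connected subgroup $L\supset H$.

The summands in \eqref{splitting} are the isotypic components of $\mathfrak g$ under $H$. Hence
$$\mathfrak l=\mathfrak h\oplus\mathfrak c'\oplus(V_\R\otimes W')$$
with $\mathfrak c'\subset\mathfrak c$ and $W'\subset W$ real subspaces. Write $\langle e_1,e_2\rangle=\ii\epsilon$. For $w\in W'$, the bracket $Z=[e_1\otimes w,e_2\otimes w]$ acts as $-\ii\epsilon|w|^2$ on $V$ and as $2\ii\epsilon\langle\cdot,w\rangle w$ on $W$. Thus
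$$[Z,e\otimes w]=e\otimes(3\ii\epsilon|w|^2w),$$
and $W'$ is a complex subspace. It follows that $L$ preserves $U'=V\oplus W'$. Also $\mathfrak l\supset\mathfrak{su}(U')$, since $\mathfrak h$ and $V_\R\otimes W'$ generate that algebra.

Set $U=gU'$. The orbit $\Gamma gL$ is compact and $L$ is transitive on $B_{U'}$, so $U$ is special and (i) holds. The group $L$ is also transitive on the complex lines tangent to $B_{U'}$. Therefore $\mu$ projects to the normalized homogeneous measure on the bundle of complex lines tangent to $Y_U$. At each point of $Y_U$ the average of $\hat\sigma$ over these lines is $(\sigma\wedge\omega^{k-1})/\omega^k$, and (ii) follows from \eqref{zeta.def}.
\end{proof}

\section{Geodesic triangles}

Here we extend two kinds of integrals from compact triangles to ideal ones. Integrals over ideal triangles were used in this way by Barge and Ghys \cite{barge-ghys}.

Let $\sigma$ be a closed $2$-form on $M$, and let $f$ be a smooth function on the unit tangent bundle of $M$ with $f(-v)=-f(v)$. Lift both to $B$. For $\tau\in B^3$, with geodesic triangle $\Delta_\tau$, set
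$$I_\sigma(\tau)=\int_{\Delta_\tau}\sigma,\qquad I_f(\tau)=\int_{\partial\Delta_\tau}f(\dot\gamma(t))\,dt,$$
where the oriented sides $\gamma$ have unit speed. Both functions are alternating and $\Gamma$-invariant, and $I_f$ is the coboundary of a $\Gamma$-invariant function of two points.

Let $\mathcal T_R\subset\mathcal T$ consist of the triples whose three sides all meet the closed ball of radius $R$ around $o$. It is compact, and every point of $\mathcal T$ has a neighborhood contained in some $\mathcal T_R$. Triangles in $B$ are uniformly thin and $M$ is compact, so there is $R_0$ such that each triple in $B^3$ has a $\Gamma$-translate in $\mathcal T_{R_0}$.

\begin{prop}\label{continuity.prop}
The functions $I_\sigma$ and $I_f$ extend continuously to $\mathcal T$.
\end{prop}
\begin{proof}
We work on $\mathcal T_R$, and $C$ denotes constants depending on $R$, $\sigma$, and $f$. On each side we mark the point closest to $o$. The marked points vary continuously with the triple.

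Let $\theta$ be the primitive of $\sigma$ obtained by integrating along the geodesics issuing from $o$. The curvature is at most $-1/4$, so the comparison theorem for Jacobi fields gives $|\theta(v)|\leq2\|\sigma\|_\infty|v^\perp|$, where $v^\perp$ is the part of $v$ orthogonal to the radial direction. Along a side, at distance $t$ from the marked point, angle comparison gives $|\dot\gamma^\perp|\leq Ce^{-t/2}$. By dominated convergence, the integral of $\theta$ over each side is continuous on $\mathcal T_R$. The sum of these three integrals extends $I_\sigma$.

Since $f$ is odd, $I_f$ is the sum over the three vertices $x$ of
$$\int_{[p,x]}f-\int_{[p',x]}f,$$
where $p$ and $p'$ are the marked points of the sides arriving at and leaving $x$. Parametrize both segments by $t=d(o,x)-d(\cdot,x)$, replaced by the corresponding Busemann function if $x\in S$. This is an arclength parameter that depends continuously on $x\in\overline B$. On both segments it starts in $[-R,R]$ and ends at $d(o,x)\in[0,\infty]$. Geodesics aimed at the same point converge exponentially, so for $t\geq R$ the two velocity vectors at time $t$ are within $Ce^{-t/2}$ of each other in the unit tangent bundle. As $f$ is Lipschitz, the difference of the two integrands is bounded by $Ce^{-t/2}$. Dominated convergence applies again.
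\end{proof}

We will use the following choice of $f$. Let $\xi$ assign smoothly to each line $\ell\in P$ a vector $\xi(\ell)\in\ell$, and put
$$f_\xi(v)=\omega(\xi(\C v),v).$$
On every complex geodesic, $\xi$ restricts to a vector field. Its divergence at a point depends only on the tangent line there, and so defines a smooth function $\div\xi$ on $P$.

A positive triple $\tau$ spans an ideal triangle $\Delta_\tau$ of area $\pi$ inside a complex geodesic. Exhausting it by compact triangles, and using the divergence theorem and Proposition \ref{continuity.prop}, we get
\begin{equation}\label{ideal.formula}
I_\sigma(\tau)=\int_{\Delta_\tau}\hat\sigma\,dA,\qquad I_{f_\xi}(\tau)=\int_{\Delta_\tau}\div\xi\,dA.
\end{equation}

\section{Nearly extremal cycles}

In this section we determine the classes for which Toledo's inequality is sharp.

\begin{thm}\label{face.thm}
If $\|\zeta\|=\langle\kappa,\zeta\rangle=1$, then $\zeta$ lies in the closed convex hull of the classes $\zeta_Y$.
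\end{thm}
\begin{proof}
Choose cycles representing $\zeta$ whose $\ell^1$-norms tend to $1$, and straighten them. Each triangle can be lifted to a triple in $\mathcal T_{R_0}$. Exchanging two vertices whenever a coefficient is negative, we obtain positive measures $\nu_i$ on $\mathcal T_{R_0}$ with total mass tending to $1$ and
$$\int I_\sigma\,d\nu_i=\langle[\sigma],\zeta\rangle,\qquad\int I_f\,d\nu_i=0$$
for all closed $\sigma$ and all odd $f$. A subsequence converges to a probability measure $\nu$, which satisfies the same identities by Proposition \ref{continuity.prop}. Taking $\sigma=\omega/\pi$ gives $\int c\,d\nu=1$. Hence $\nu$ is carried by positive triples.

Define a probability measure $\bar\mu$ on $P$ by
$$\int\varphi\,d\bar\mu=\frac1\pi\int\Big(\int_{\Delta_\tau}\varphi(T_p\Delta_\tau)\,dA(p)\Big)d\nu(\tau),$$
and let $\mu$ be its $K$-invariant lift to $\Gamma\backslash G$. From \eqref{ideal.formula} we have
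\begin{equation}\label{mu.identities}
\pi\int\hat\sigma\,d\mu=\langle[\sigma],\zeta\rangle\quad\text{and}\quad\int\div\xi\,d\bar\mu=0.
\end{equation}

\medskip
\noindent{\bf Claim:} \emph{The measure $\mu$ is $H$-invariant.}
\medskip

This is an instance of Sullivan's correspondence between foliation cycles and invariant measures \cite{sullivan}, and it can be checked directly. Identify a vector $A\in\ell_0$ with the element of $\mathfrak h$ that generates the transvection through $o$ in that direction. Given $\varphi\in C^\infty(\Gamma\backslash G)$, set
$$\xi(g\ell_0)=\int_K\varphi(gk)\,(gk)_*A\,dk.$$
Let $A_1,A_2$ be an orthonormal basis of $\ell_0$. Transvections induce parallel transport along their axes, so
\begin{align*}
\div\xi(g\ell_0)&=\int_K\sum_{j=1}^2\bar h(k_*A,A_j)\,\frac{d}{dt}\Big|_{t=0}\varphi(g\exp(tA_j)k)\,dk\\
&=\int_K\frac{d}{dt}\Big|_{t=0}\varphi(gk\exp(tA))\,dk,
\end{align*}
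where $\bar h$ is the metric of $B$. The second identity in \eqref{mu.identities} now says that $\int A\varphi\,d\mu=0$ for all $\varphi$. Thus $\mu$ is invariant under $\exp(tA)$. These one-parameter groups generate $H$, which proves the claim.

\medskip
Decompose $\mu$ into ergodic components. By Proposition \ref{ratner.prop} (ii) and the first identity in \eqref{mu.identities},
$$\langle[\sigma],\zeta\rangle\leq\sup_Y\,\langle[\sigma],\zeta_Y\rangle$$
for every closed $2$-form $\sigma$. Hence no hyperplane strictly separates $\zeta$ from the classes $\zeta_Y$.
\end{proof}

\section{Extremal cocycles}

We now turn to the dual statement, which is where the hypothesis $n\geq2$ matters.

\begin{thm}\label{cocycle.thm}
If $\beta\in\mathcal Z$ satisfies $\|\beta\|_\infty\leq1$ and $\langle\beta,\zeta_M\rangle=1$, then $\beta=c$.
\end{thm}

For $n=1$ this is false, since every point of Teichm\"uller space gives such a cocycle.

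The proof needs two lemmas. The first treats smooth cocycles and uses no group invariance. For an antisymmetric function $u$ on $S^{(2)}$ write
$$\delta u(x,y,z)=u(x,y)+u(y,z)+u(z,x).$$
If $u$ is smooth, let $d_1d_2u$ be the closed $2$-form on $S^{(2)}$ given in local coordinates by $\sum\partial_{x_j}\partial_{y_l}u\;dx_j\wedge dy_l$. It is determined by $\delta u$. We normalize the determinant on $V_\R$ by $\det(e_1,e_2)=1$.

\begin{lemm}\label{hessian.lemm}
Let $u$ be smooth and antisymmetric on $S^{(2)}$, and assume that $\delta u$ attains its maximum at every positive triple. Then there is a unique closed $2$-form $\Omega$ on $\mathcal C$ with $\ch^*\Omega=d_1d_2u$. At $C_0$ it is given by
\begin{equation}\label{omega.shape}
\Omega(e\otimes w,e'\otimes w')=\det(e,e')\,Q(w,w'),
\end{equation}
where $Q$ is a positive semidefinite symmetric real bilinear form on $W$.
\end{lemm}
\begin{proof}
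Write $\partial_2u(x,y)\in T_y^*S$ for the differential in the second variable. If $(x,y,z)$ is a positive triple, then $y$ is a local minimum of $u(z,\cdot)-u(x,\cdot)$. Given three distinct points $x,y,z$ of a chain, one of $(x,y,z)$ and $(z,y,x)$ is positive. Hence
\begin{equation}\label{first.order}
\partial_2u(x,y)=\partial_2u(z,y)\quad\text{for all distinct $x,y,z$ on a chain.}
\end{equation}

Differentiate \eqref{first.order} with $x$ moving along the chain. We find that $(v,0)$ is in the kernel of $d_1d_2u$ at $(x,y)$ whenever $v$ is tangent to $\ch(x,y)$ at $x$. By antisymmetry of $u$, so is $(0,v')$ whenever $v'$ is tangent to that chain at $y$. These vectors span the tangent spaces to the fibers of $\ch$. The fibers are connected and $d_1d_2u$ is closed, so it is the pullback of a unique $2$-form $\Omega$ on $\mathcal C$, which is closed.

The elements of $e\otimes W$ fix the point $[e]$, and $d_1d_2u$ vanishes on pairs of vectors with zero first component. Since $\ch$ is equivariant,
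$$\Omega(e\otimes w,e\otimes w')=0\quad\text{for all }e\in V_\R\text{ and }w,w'\in W.$$
Apply this with $e=e_1$, $e_2$, and $e_1+e_2$. It shows that the form $Q(w,w')=\Omega(e_1\otimes w,e_2\otimes w')$ is symmetric and that \eqref{omega.shape} holds.

It remains to check the sign. Let $x=[e_1]$, $y=[e_1+e_2]$, and $z=[e_2]$. Given $w\in W$, the group $g_t=\exp(t\,e_2\otimes w)$ fixes $z$. Put $x_t=g_tx$ and $y_t=g_ty$, so that $x_t,y_t,z$ lie on a chain. The function
$$F(t)=u(z,y_t)-u(x,y_t)$$
has a local minimum at $0$. By \eqref{first.order},
$$F'(t)=\big(\partial_2u(x_t,y_t)-\partial_2u(x,y_t)\big)(\dot y_t),$$
and therefore
$$0\leq F''(0)=d_1d_2u\big((\dot x_0,0),(0,\dot y_0)\big).$$
Now $e_1\otimes w$ fixes $x$ and $(e_1+e_2)\otimes w$ fixes $y$. So the tangent vectors $(\dot x_0,0)$ and $(0,\dot y_0)$ at $(x,y)$ are those generated by $(e_1+e_2)\otimes w$ and $-e_1\otimes w$, respectively. We conclude that
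$$0\leq\Omega\big((e_1+e_2)\otimes w,-e_1\otimes w\big)=Q(w,w).\qedhere$$
\end{proof}

The second lemma provides non-concentration. It is a simple case of a general property of normal currents \cite[Section 4.1]{federer}.

\begin{lemm}\label{support.lemm}
Let $\Theta$ be a $2$-form whose coefficients are signed Radon measures, and suppose that it is closed in the sense of distributions. Then its coefficients vanish on the Borel subsets of any submanifold of codimension at least three.
\end{lemm}
\begin{proof}
Take local coordinates $s_1,\dots,s_d$ in which the submanifold is contained in $Z=\{s_1=s_2=s_3=0\}$. Choose $\rho\in C_c^\infty(\R^3)$ equal to $1$ near the origin, and set $\rho_\varepsilon=\rho((s_1,s_2,s_3)/\varepsilon)$.

Let $\phi$ be a compactly supported smooth $(d-3)$-form and let $j\leq3$. The forms $d(\rho_\varepsilon s_j\phi)$ are uniformly bounded, and as $\varepsilon\to0$ they converge pointwise to $1_Z\,ds_j\wedge\phi$. Since $\int\Theta\wedge d(\rho_\varepsilon s_j\phi)=0$, dominated convergence gives
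$$(1_Z\Theta)\wedge ds_j=0\quad\text{for }j=1,2,3.$$
Every monomial $ds_a\wedge ds_b$ omits one of $ds_1,ds_2,ds_3$, and so $1_Z\Theta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cocycle.thm}]
We first smooth $\beta$. Let $\eta$ be a bounded antisymmetric Borel function that agrees almost everywhere with $(x,y)\mapsto\int_S\beta(x',x,y)\,dx'$, where $dx'$ is the round probability measure. The cocycle identity gives $\beta=\delta\eta$ almost everywhere. For $\psi\in C_c^\infty(G)$ set
$$u_\psi(x,y)=\int_G\psi(g)\,\eta(gx,gy)\,dg,\qquad\bar\psi(g)=\sum_{\gamma\in\Gamma}\psi(\gamma g),$$
and for $h\in G$ set $\psi^h(g)=\psi(gh^{-1})$. Then
\begin{equation}\label{equivariance}
u_\psi(hx,hy)=u_{\psi^h}(x,y).
\end{equation}
The right side is smooth in $h$ and $G$ is transitive on $S^{(2)}$, so $u_\psi$ is smooth on $S^{(2)}$. For almost every $\tau$ we have
\begin{equation}\label{smoothed}
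\delta u_\psi(\tau)=\int_G\psi(g)\,\beta(g\tau)\,dg=\int_{\Gamma\backslash G}\bar\psi(g)\,\beta(g\tau)\,dg.
\end{equation}

Suppose $\psi\geq0$. From \eqref{smoothed}, the bound $\beta\leq1$, and \eqref{transfer}, we get
$$0\leq\int_G\psi\,dg-\delta u_\psi(\tau)\leq(\sup\bar\psi)\,(1-c(\tau))$$
for almost every $\tau$. By continuity this holds on all of $S^{(3)}$. Hence $\delta u_\psi$ attains its maximum at every positive triple, and Lemma \ref{hessian.lemm} gives a closed form $\Omega_\psi$ and a bilinear form $Q_\psi\geq0$.

We extend $\Omega_\psi$ and $Q_\psi$ by linearity to all $\psi\in C_c^\infty(G)$. By \eqref{smoothed} they depend only on $\bar\psi$, and by \eqref{equivariance}
\begin{equation}\label{omega.equivariance}
\Omega_{\psi^h}=h^*\Omega_\psi\quad\text{for all }h\in G.
\end{equation}
An element $h\in H$ fixes $C_0$ and acts on $\mathfrak m=V_\R\otimes W$ through $\mathrm{SL}(V_\R)$. It therefore preserves every form of the type \eqref{omega.shape}, and so $Q_{\psi^h}=Q_\psi$.

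For each $w\in W$ the functional $\psi\mapsto Q_\psi(w,w)$ is nonnegative on nonnegative functions, and hence is a Radon measure on $G$. Fix a real basis $\{w_j\}$ of $W$. Polarizing, we obtain signed Radon measures $\mu_{jl}$ on $G$ with
$$Q_\psi(w_j,w_l)=\int_G\psi\,d\mu_{jl}.$$
They are invariant under $\Gamma$ on the left and under $H$ on the right. Positivity gives $|\mu_{jl}|\leq\mu$, where $\mu=\sum_j\mu_{jj}$.

\medskip
\noindent{\bf Claim:} \emph{If $U\neq\C^{n+1}$ is a special subspace, then $\mu(G_U)=0$.}
\medskip

Define left-invariant $1$-forms $\vartheta^1_j,\vartheta^2_j$ on $G$ by writing the $\mathfrak m$-component of $X\in\mathfrak g$ as
$$\sum_j\big(\vartheta^1_j(X)e_1+\vartheta^2_j(X)e_2\big)\otimes w_j.$$
By \eqref{omega.shape} and \eqref{omega.equivariance}, the pullback of $\Omega_\psi$ under the map $g\mapsto gC_0$ is the closed form whose value at $g$ is
$$\sum_{j,l}\Big(\int_G\psi(hg^{-1})\,d\mu_{jl}(h)\Big)\,\vartheta^1_j\wedge\vartheta^2_l.$$
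Let $\psi$ run through an approximate identity. The coefficients, viewed as densities with respect to Haar measure, converge weakly to $\mu_{jl}$. Hence
$$\Theta=\sum_{j,l}\mu_{jl}\,\vartheta^1_j\wedge\vartheta^2_l$$
is closed in the sense of distributions. The forms $\vartheta^1_j\wedge\vartheta^2_l$ are linearly independent at every point, and $G_U$ has codimension at least four. The claim follows from Lemma \ref{support.lemm}.

\medskip
The measure $\mu$ descends to a finite $H$-invariant measure on the compact space $\Gamma\backslash G$. There are countably many special subspaces, so the claim and Proposition \ref{ratner.prop} (i) show that almost every ergodic component of $\mu$ is Haar measure. Thus $\mu$ is a multiple of Haar measure. Each $\mu_{jl}$ then has an $H$-invariant density on $\Gamma\backslash G$, which is constant by Moore's ergodicity theorem.

Now let $\int_G\psi\,dg=0$. We have just shown that $Q_{\psi^h}=0$ for all $h\in G$. By \eqref{omega.equivariance} we get $\Omega_\psi=0$, that is, $d_1d_2u_\psi=0$. As $S\setminus\{y\}$ is connected, $\partial_2u_\psi(x,y)$ does not depend on $x$. So $\delta u_\psi$ has zero derivative in its second variable and, being alternating, in all three. The space $S^{(3)}$ is connected because $\dim S\geq3$, and a constant alternating function is zero. Hence $\delta u_\psi=0$.

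It follows that $\delta u_\psi$ is the same function for all $\psi$ with integral one. Taking an approximate identity in \eqref{smoothed} shows that this function is $\beta$. Taking $\psi$ with $\bar\psi=1$ and using \eqref{transfer} shows that it is $c$.
\end{proof}

\section{Proof of Theorem \ref{main.thm}}

We have $\|\zeta_M\|=1$ by Lemma \ref{norm.one}. Theorems \ref{boundary.thm} and \ref{cocycle.thm}, together with \eqref{derivative}, give
\begin{equation}\label{limit.kappa}
\lim_{t\to+\infty}\big(\|\zeta+t\zeta_M\|-t\big)=\langle\kappa,\zeta\rangle\quad\text{for all }\zeta\in H_2(M;\R).
\end{equation}
A convex function on a finite dimensional space is differentiable at any point where its directional derivative is linear. This proves (a).

The face in (b) is closed and convex, and it contains every $\zeta_Y$ by Lemma \ref{norm.one}. The reverse inclusion is Theorem \ref{face.thm}.

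For (c), let $\sigma$ be the real part of a nonzero holomorphic $2$-form. By Hodge theory $\sigma$ is closed and $[\sigma]\neq0$, so there is an integral class $\zeta_0$ with $\langle[\sigma],\zeta_0\rangle\neq0$. For reasons of type, $\sigma\wedge\omega^{k-1}$ vanishes on every complex submanifold of dimension $k$. Thus $[\sigma]$ vanishes on each $\zeta_Y$ and, by (b), on each class $\zeta$ with $\|\zeta\|=\langle\kappa,\zeta\rangle$. It does not vanish on $\zeta_0+t\zeta_M$. Therefore
$$E(t)=\|\zeta_0+t\zeta_M\|-\langle\kappa,\zeta_0\rangle-t>0\quad\text{for all }t,$$
while $E(t)\to0$ as $t\to+\infty$ by \eqref{limit.kappa}.

If the unit ball were a polyhedron, the norm would be the maximum of finitely many linear functions, and $E$ would be affine for large $t$. An affine function that tends to zero vanishes identically, which is a contradiction. This proves (c).

Similarly, suppose the norms of all integral classes were rational with a common denominator. Since $\kappa$ and $\zeta_M$ are rational, $E$ would take values in a discrete subgroup of $\R$ along an arithmetic progression. This is again impossible.

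Finally, let $n=2$, and write $q=h^{1,0}(M)$ and $p_g=h^{2,0}(M)$. Hirzebruch proportionality gives $c_1^2=3c_2>0$, and Noether's formula becomes
$$1-q+p_g=c_2/3>0.$$
If the unit ball is a polyhedron then $p_g=0$ by (c). Hence $q=0$ and $c_2=3$, and so $b_2(M)=1$. Conversely, if $b_2(M)=1$ the unit ball is an interval. Note that $b_2(M)=1$ forces $p_g=0$ and hence $c_2=3$, whereas a nontrivial finite cover has $c_2\geq6$. \qed

\section{Proof of Theorem \ref{slope.thm}}

We attach a one-holed torus to $M$ along a commutator, and use Theorem \ref{cocycle.thm} to express a directional derivative in terms of a rotation angle. Rotation numbers are also the source of transcendence in \cite{zhuang}. Their relation with Toledo invariants is developed in \cite{biw}.

Let $\Lambda$ be a group and let $\alpha\in H^2_b(\Lambda;\R)$ be represented by a normalized bounded cocycle $\varepsilon$. Form the central extension $\R\times\Lambda$ with product
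$$(s,u)(t,v)=(s+t+\varepsilon(u,v),uv).$$
The first coordinate is a quasimorphism. Its homogenization $\Phi$ satisfies $\Phi(tx)=t+\Phi(x)$ for $t$ in the central subgroup $\R$. For $g,h\in\Lambda$, with arbitrary lifts $\tilde g,\tilde h$, set
$$T_\alpha(g,h)=\Phi([\tilde g,\tilde h]).$$
This number is linear in $\alpha$, and depends only on $g$, $h$, and the restriction of $\alpha$ to a subgroup containing them.

A relation $[a,b]=[g,h]$ in $\Lambda$ defines a map from a closed surface of genus two. Let $\zeta_1\in H_2(\Lambda;\Z)$ be its class. For one of the two orientations, $\langle\alpha,\zeta_1\rangle$ is the central element $[\tilde a,\tilde b][\tilde g,\tilde h]^{-1}$, and so
\begin{equation}\label{genus.two}
\langle\alpha,\zeta_1\rangle=T_\alpha(a,b)-T_\alpha(g,h).
\end{equation}

\begin{lemm}\label{transcendental.lemm}
There are $g,h\in\Gamma$ with $[g,h]\neq1$ such that $T_c(g,h)$ is transcendental.
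\end{lemm}
\begin{proof}
Take $g,h\in\Gamma$ with $[g,h]\neq1$, lift them to $\mathrm{SU}(n,1)$, and let $\gamma$ be the commutator of the lifts. It is loxodromic. Let $\lambda$ be its eigenvalue of largest modulus, so that $1/\bar\lambda$ is another eigenvalue. We first show that
\begin{equation}\label{angle}
e^{\ii\pi T_c(g,h)}=\lambda/\bar\lambda.
\end{equation}

For $u\in\mathrm{SU}(n,1)$ and $p\in\overline B$, define $j(u,p)$ by $u(p,1)=j(u,p)(up,1)$. Then
$$j(uv,p)=j(u,vp)\,j(v,p)\quad\text{and}\quad j(u,p)=j(u,o)\big(1-p\cdot\overline{u^{-1}o}\big).$$
It follows that $A(u)=\frac2\pi\arg j(u,o)\in\R/4\Z$ satisfies
$$A(uv)-A(u)-A(v)=c(o,uo,uvo)\mod4.$$

Let the free group $F=F(a,b)$ act on $\C^{n+1}$ through the lifts of $g$ and $h$. Map it also to the central extension defined by $\varepsilon(u,v)=c(o,uo,uvo)$, by $a\mapsto\tilde g$ and $b\mapsto\tilde h$, and let $\varphi:F\to\R$ be the first coordinate. Then $\varphi-A$ is a homomorphism $F\to\R/4\Z$, and so it vanishes on the powers of $[a,b]$. The differences
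$$\varphi([a,b]^{m+1})-\varphi([a,b]^m)=\varphi([a,b])+c(o,\gamma o,\gamma^{m+1}o)$$
converge as $m\to\infty$, because $\gamma^mo$ tends to the attracting fixed point of $\gamma$. Their limit is the homogenized value $T_c(g,h)$. Modulo $4$ they equal $\frac2\pi\arg j(\gamma,\gamma^mo)$, which tends to $\frac2\pi\arg\lambda$. This proves \eqref{angle}.

By local rigidity, the preimage $\tilde\Gamma$ of $\Gamma$ in $\mathrm{SU}(n,1)$ is conjugate to a group of matrices over a number field \cite[Chapters VI and VII]{raghunathan}. The number $\lambda/\bar\lambda$ is a product of two eigenvalues of $\gamma$, so it is algebraic, of degree bounded independently of $g$ and $h$.

Suppose that it is always a root of unity. Then there is a multiple $N$ of $n+1$ such that
$$\det\big({\textstyle\bigwedge^2}[u,v]^N-\mathrm{Id}\big)=0\quad\text{for all }u,v\in\tilde\Gamma.$$
By the Borel density theorem this identity holds for all $u,v\in\mathrm{SL}_{n+1}(\C)$. Every element of that group is a commutator, and since $n+1\geq3$ a generic diagonal matrix violates the identity. Hence we can choose $g,h$ so that $\lambda/\bar\lambda$ is not a root of unity.

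For this choice, \eqref{angle} shows that $T_c(g,h)$ is irrational and that $e^{\ii\pi T_c(g,h)}$ is algebraic. The Gelfond--Schneider theorem implies that $T_c(g,h)$ is transcendental.
\end{proof}

With $g,h$ as in the lemma, define
$$\Lambda=\Gamma*_{[g,h]=[a,b]}F(a,b).$$
The edge group is infinite cyclic and malnormal in $F$, so $\Lambda$ is hyperbolic \cite{bestvina-feighn,kharlampovich-myasnikov}. The assignment $a\mapsto g$, $b\mapsto h$ retracts $\Lambda$ onto $\Gamma$. Hence $\zeta_M$ still has norm one in $H_2(\Lambda;\R)$.

Consider the classes $\alpha\in H^2_b(\Lambda;\R)$ with $\|\alpha\|\leq1$ and $\langle\alpha,\zeta_M\rangle=1$. By Theorem \ref{cocycle.thm}, each of them restricts to $c$ on $\Gamma$. Its restriction to $F$ has norm at most one.

Conversely, every class on $F$ of norm at most one occurs in this way. Indeed, for a graph of countable groups with amenable edge groups, any family of degree two bounded classes on the vertex groups extends to a class whose norm is the maximum of their norms \cite[Theorem 1]{bbfipp}.

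Set
$$s=\sup\{T_\alpha(a,b):\alpha\in H^2_b(F;\R),\ \|\alpha\|\leq1\}.$$
Since the unit ball of $H^2_b(F;\R)$ is symmetric, \eqref{derivative} and \eqref{genus.two} give
$$\lim_{t\to+\infty}\big(\|\pm\zeta_1+t\zeta_M\|-t\big)=s\mp T_c(g,h).$$
The two limits differ by the transcendental number $2T_c(g,h)$, so at least one of them is transcendental. Theorem \ref{slope.thm} follows by taking $\zeta'=\pm\zeta_1$ and letting $\zeta$ be a positive integral multiple of $\zeta_M$ that is an integral class. \qed

\end{document}
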